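\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vr}{\varepsilon}

\begin{document}

\title{\bf\Large The sharp Hardy-Littlewood-Sobolev inequality on the light cone and a strongly indefinite critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the best constant and all extremal functions in Strichartz's $L^{4/3}\to L^4$ estimate for the time-symmetric fundamental solution of the wave operator on $\R^{1+3}$. With $Q(x)=x_0^2-x_1^2-x_2^2-x_3^2$, the result is
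$$
\Big|\iint f(x)g(y)\,\delta(Q(x-y))\,dxdy\Big|\leq\sqrt{8/\pi}\;|f|_{4/3}|g|_{4/3}.
$$
The proof decomposes the kernel along light rays and applies the Calabi-Yau theorem on twistor space. It also identifies the best constant for the Cauchy problem on $(0,\pi)\times S^3$, that is, on de Sitter space. As an application we obtain time-periodic solutions of the critical equation $u_{\tau\tau}-\Delta_{S^3}u+u+Vu=u^3$ when $0$ is not in the spectrum of the linear part and $V$ has negative integral along one light ray.
\end{abstract}

\section{\large Introduction and main results}

This paper deals with the inhomogeneous wave equation
\begin{equation}\label{W}
\partial_{x_0}^2u-\Delta u=f\quad\mbox{in }\R^{1+3}
\end{equation}
and with the conformally invariant estimate
\begin{equation}\label{Str}
|u|_4\leq C|f|_{4/3},
\end{equation}
where $|\cdot|_p$ is the Lebesgue norm. Strichartz \cite{St} proved \eqref{Str} in 1970 for the retarded solution, and it is a basic tool for the cubic wave equation. It was extended to quadratic forms of other signatures in \cite{KRS} and to the hyperbolic Riesz potentials in \cite{O}; see \cite{SS} for recent developments. These works determine exponents and leave the best constants open.

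For the Laplace operator the best constant is classical. It is contained in the following theorem of Lieb \cite{L}.

\begin{Prop}\label{HLS}
Let $0<\mu<N$ and $p=2N/(2N-\mu)$. Among nonzero $f,g\in L^p(\R^N)$, the quotient
$$
\frac{1}{|f|_p|g|_p}\Big|\iint\frac{f(x)g(y)}{|x-y|^{\mu}}dxdy\Big|
$$
is maximal exactly when $f$ and $g$ are multiples of the same function $(b^2+|x-a|^2)^{-(2N-\mu)/2}$, with $a\in\R^N$ and $b>0$.
\end{Prop}

The Euclidean form of \eqref{Str} is the case $N=4$, $\mu=2$. In Minkowski space the role of $|x|^{-2}$ is played by the invariant measure $\delta(Q)$ on the light cone,
$$
Q(x)=x_0^2-x_1^2-x_2^2-x_3^2,\qquad
\int\phi\,\delta(Q)\,dx=\sum_{\pm}\int_{\R^3}\phi(\pm|y|,y)\frac{dy}{2|y|}.
$$
Indeed, $\frac1{4\pi}\delta(Q)$ is the half-sum of the retarded and advanced fundamental solutions of \eqref{W}. This kernel is neither symmetric decreasing nor positive definite. Hence neither the rearrangement argument of \cite{L} nor the rearrangement-free argument of Frank and Lieb \cite{FL} applies as it stands.

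Several neighbouring problems have been solved. Foschi \cite{F} found the sharp $L^4$ estimate for free waves in $\R^{1+3}$, which is related to the difference of the two fundamental solutions. Negro \cite{N} refined it by means of the Penrose compactification; see also the survey \cite{NOT}. Christ \cite{C} and Drouot \cite{Dr} obtained sharp inequalities for the Radon and $k$-plane transforms, and the sharp curl-Sobolev inequality is the subject of \cite{WZ}. As far as we know, no sharp form of \eqref{Str} has been found for any fundamental solution of the wave operator. Our first result gives one. In its statement $Q$ is extended to $\C^4$ as a polynomial.

\begin{thm}\label{T1}
For all real valued $f,g\in L^{4/3}(\R^{1+3})$,
\begin{equation}\label{main}
\Big|\iint f(x)g(y)\,\delta(Q(x-y))\,dxdy\Big|\leq\sqrt{\frac8\pi}\;|f|_{4/3}|g|_{4/3}.
\end{equation}
For nonzero $f,g$, equality holds if and only if both are multiples of the same function
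\begin{equation}\label{ext}
|Q(x-a-ib)|^{-3},\qquad a,b\in\R^4,\quad Q(b)>0.
\end{equation}
In particular, the best constant in \eqref{Str} for $u=\frac1{4\pi}\delta(Q)*f$ is $(2\pi^3)^{-1/2}$.
\end{thm}

The same method treats a Cauchy problem. Let
$$
L=\partial_\tau^2-\Delta_{S^3}+1
$$
be the conformal wave operator on $\R\times S^3$. The strip $(0,\pi)\times S^3$ is conformal to de Sitter space. Let $c_*$ be the best constant in the inequality
$$
|y|_{L^4(0,\pi)}\leq c_*|y''+y|_{L^{4/3}(0,\pi)},\qquad y(0)=y'(0)=0.
$$

\begin{thm}\label{T2}
Let $u$ be the solution of $Lu=f$ on $(0,\pi)\times S^3$ with zero Cauchy data at $\tau=0$. Then
$$
|u|_{L^4((0,\pi)\times S^3)}\leq\frac{c_*}{\sqrt{2\pi^2}}\,|f|_{L^{4/3}((0,\pi)\times S^3)}.
$$
The constant is sharp, and it is attained by a source that depends only on $\tau$.
\end{thm}

We apply these ideas to the critical equation
\begin{equation}\label{CW}
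\left\{\begin{array}{l}
Lu+V(\tau,\eta)u=u^3\quad\mbox{in }\R\times S^3,\\
u(\tau+\pi,-\eta)=u(\tau,\eta).
\end{array}\right.
\end{equation}
Its solutions are $2\pi$-periodic in time. They are functions on the compactified Minkowski space $\cm=(S^1\times S^3)/\pm$, whose volume is $2\pi^3$. By a solution we mean a distributional solution in $L^4(\cm)$, and its action is $\frac14\int_\cm u^4\,d\tau d\eta$. The spectrum of $L$ on $\cm$ is discrete and unbounded in both directions, so the problem is strongly indefinite.

The global variational theory of periodic waves on spheres \cite{Z,K} assumes subcritical growth, which on $S^3$ excludes the cubic term. For the cubic equation, small periodic solutions in special symmetry classes were constructed in \cite{CS,BLS}. Here we impose no smallness and no symmetry beyond the periodicity in \eqref{CW}. A \emph{light ray} is a curve $\tau\mapsto(\tau,\eta(\tau))$, where $\eta(\cdot)$ is a unit speed geodesic of $S^3$. It closes up in $\cm$ after time $\pi$. Our assumptions are:
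\begin{itemize}
\item[$(V_1)$] $V\in C(\cm,\R)$;
\item[$(V_2)$] $0$ is not in the spectrum of $L+V$ in $L^2(\cm)$;
\item[$(V_3)$] $\int_\gamma V\,d\tau<0$ for at least one light ray $\gamma$.
\end{itemize}

\begin{thm}\label{T3}
(i) If $V=0$, every nontrivial solution of \eqref{CW} has action at least $\pi^3/2$. Equality holds exactly for the conformal images of $u=\pm1$.

(ii) If $(V_1)$--$(V_3)$ hold, then \eqref{CW} has a solution of least action among all nontrivial solutions, and its action is less than $\pi^3/2$.
\end{thm}

\begin{Rem}\label{R1}
(i) The main step is a sharp inequality for the light ray transform, Proposition \ref{key}. It uses Penrose's correspondence \cite{P}, in which light rays form a real hypersurface of $\CP^3$ and points of $\cm$ are projective lines in that hypersurface. Combining Yau's theorem \cite{Y} with the arithmetic-geometric mean inequality, and concentrating the prescribed volume form, are known devices in complex geometry; see \cite{De,Po}. A real analogue is Serre's compensated integrability \cite{Se}.

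(ii) Theorem \ref{T3}(ii) follows the scheme of Brezis and Nirenberg \cite{BN}, in a dual formulation as in \cite{BCN}. For strongly indefinite elliptic equations that scheme was carried out in \cite{ChS} and, with the extremals of Proposition \ref{HLS}, in \cite{GY}. In those papers the extremals concentrate at a point where the potential is negative. Here they concentrate along a light ray, which accounts for $(V_3)$.
\end{Rem}

\begin{Rem}\label{R2}
(i) We do not determine the best constant for the \emph{retarded} solution on $\R^{1+3}$. It is at least $(2\pi^3)^{-1/2}$ by Theorem \ref{T1}. It is at most $c_*(2\pi^2)^{-1/2}$ by Theorem \ref{T2}, since the Penrose map of Section 2 sends $\{x_0>0\}$ into the strip $0<\tau<\pi$.

(ii) The form of the extremals does not persist in higher dimensions. In $\R^{1+d}$ the invariant exponent for $\delta(Q)$ is $(d+1)/d$. After compactification the kernel acts on functions of $\tau$ as a multiple of $|\sin(\tau-\tau')|^{d-2}$, and the analogue of \eqref{ext} is the constant function. Replacing the pair $1,1$ by $1\pm\vr\cos2\tau$ multiplies the quotient by $1+\frac{d-3}{2d}\vr^2+o(\vr^2)$. So constants are not extremal when $d\geq4$.
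\end{Rem}

Section 2 transfers the problem to $\cm$, reduces it to light rays and proves the inequality for the light ray transform. Section 3 classifies the extremals, estimates the variational level of \eqref{CW} and completes the proofs.

\section{\large Light rays and twistor geometry}

From now on the functions in our inequalities are real valued. Compact groups, including $\T=\R/2\pi\mathbb{Z}$, carry their Haar probability measures, and $\|\cdot\|_p$, $\langle\cdot,\cdot\rangle$ refer to these measures. We write $\hat\phi_j$ for Fourier coefficients on $\T$.

On $\R^6$, and bilinearly on $\C^6$, put
$$
[X,X']=X_1X_1'+X_2X_2'-X_3X_3'-\dots-X_6X_6',
$$
and let $\cn$ be the set of nonzero real null vectors. We view $S^1\times S^3$ as the set of points $(\cos\tau,\sin\tau,\eta)\in\cn$. We identify $\eta=(X_3,\dots,X_6)$ with the matrix in $SU(2)$ whose first column is $(X_3+iX_4,X_5+iX_6)$. Then $(\tau,\eta)\mapsto U=e^{i\tau}\eta$ identifies $\cm$ with $U(2)$, and $d\tau d\eta=2\pi^3dU$.

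For $x\in\C^4$ set
$$
X(x)=\Big(\frac{1-Q(x)}2,\,x_0,\,\frac{1+Q(x)}2,\,x_1,x_2,x_3\Big),
$$
so that
\begin{equation}\label{XX}
[X(x),X(y)]=-\tfrac12Q(x-y).
\end{equation}
For real $x$ let $\Omega(x)=2/|Q(x+ie_0)|$, where $e_0=(1,0,0,0)$. The Penrose map $P(x)=\Omega(x)X(x)$ is a conformal diffeomorphism from $\R^{1+3}$ onto a subset of full measure in $\cm$. It pulls $d\tau d\eta$ back to $\Omega^4dx$.

For a unit vector $\xi\in\C^2$ let $R_\xi(\theta)=I+(e^{i\theta}-1)\xi\xi^*$. With $d\xi$ the uniform probability measure, define
\begin{equation}\label{K}
Kf(U)=\frac14\int_0^{2\pi}\int f(UR_\xi(\theta))\sin\frac\theta2\,d\xi d\theta.
\end{equation}
This is convolution with a symmetric probability measure on $U(2)$.

\begin{lem}\label{LK}
(i) $K=L^{-1}$ on $L^2(\cm)$. If $\mathcal Y_l$ is a spherical harmonic of degree $l$ and $k\equiv l\pmod 2$, then $K$ multiplies $e^{ik\tau}\mathcal Y_l$ by $((l+1)^2-k^2)^{-1}$. Moreover,
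\begin{equation}\label{gap}
|(l+1)^2-k^2|\geq\max\{3,\ l+1+|k|\}\quad\mbox{unless }k=l=0.
\end{equation}
(ii) If $f=\Omega^3\,\tilde f\circ P$ and $g=\Omega^3\,\tilde g\circ P$ are nonnegative, then
$$
\iint f(x)g(y)\,\delta(Q(x-y))\,dxdy=8\pi^4\langle\tilde g,K\tilde f\rangle,\qquad
|f|_{4/3}=(2\pi^3)^{3/4}\|\tilde f\|_{4/3}.
$$
\end{lem}
\begin{proof}
The matrix $e^{-it}R_\xi(2t)$ is uniformly distributed on the sphere of radius $t$ about the identity in $S^3$. If $M_t$ denotes the mean over spheres of radius $t$, it follows that
\begin{equation}\label{K2}
Kf(\tau,\cdot)=\frac12\int_0^\pi M_tf(\tau+t,\cdot)\sin t\,dt.
\end{equation}
We have $M_t\mathcal Y_l=\frac{\sin(l+1)t}{(l+1)\sin t}\mathcal Y_l$. Since $l+1+k$ is odd, integration gives the stated eigenvalue, and \eqref{gap} follows as well.

Let $t$ be the time difference of $P(x)$ and $P(y)$, and let $d$ be their distance in $S^3$. By \eqref{XX},
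$$
\delta(Q(x-y))=\Omega(x)\Omega(y)\,\delta\big(2(\cos t-\cos d)\big).
$$
This is the usual change of defining function off the diagonal, and neither measure charges the diagonal. Fix the first point and let the second range over the fundamental domain $0<t<\pi$. The volume element is $4\pi\sin^2d\,dd\,dt$ times the uniform probability on $S^2$. The delta function turns it into $2\pi\sin t\,dt$ on $\{d=t\}$. By \eqref{K2}, the inner integral is $4\pi K\tilde f$, and (ii) follows.
\end{proof}

Let $\Box_{2,4}=\partial_1^2+\partial_2^2-\partial_3^2-\dots-\partial_6^2$. In polar coordinates $(r,\tau)$ on $\R^2$ and $(\rho,\eta)$ on $\R^4$, at $r=\rho=1$,
$$
\Box_{2,4}=(r\partial_r)^2-(\rho\partial_\rho+1)^2+L.
$$
Hence, if $u$ is smooth near $\cn$ and homogeneous of degree $-1$, Euler's relation gives
\begin{equation}\label{amb}
Lu=\Box_{2,4}u\quad\mbox{on }S^1\times S^3.
\end{equation}
We call linear coordinates $Y_1,\dots,Y_6$ \emph{orthonormal} if $[\cdot,\cdot]$ has its standard form in them. A \emph{bubble} is a function
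$$
u=(Y_1^2+Y_2^2)^{-1/2}
$$
on $\cm$, with $Y$ orthonormal. The bubbles are the images of $u=1$ under the conformal group $O(2,4)$. By \eqref{amb}, each of them solves $Lu=u^3$.

\begin{lem}\label{LB}
If $u$ is a bubble, then $\Omega^3\,u^3\circ P$ is a multiple of a function \eqref{ext}.
\end{lem}
\begin{proof}
Write $Y_1+iY_2=[X,\Xi]$, where $[\Xi,\Xi]=0$ and $[\Xi,\bar\Xi]=2$. This linear form has no zero on $\cn$. Evaluating it at $(1,0,-1,0,0,0)$ gives $\Xi_1+\Xi_3\neq0$. So $\Xi$ is a multiple of $X(z)$ for some $z=a+ib\in\C^4$. By \eqref{XX}, $2Q(b)=[X(z),X(\bar z)]>0$. Finally, $\Omega(x)u(P(x))=|[X(x),\Xi]|^{-1}$ is a multiple of $|Q(x-z)|^{-1}$.
\end{proof}

We parametrize the light rays by
$$
\gamma(\theta)=\gamma_{A,B}(\theta)=B\diag(1,e^{i\theta})A^{-1},\qquad A,B\in SU(2),
$$
so that $\theta=2\tau$, and we write $d\gamma=dAdB$. Two facts are immediate. First,
\begin{equation}\label{mp}
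(A,B,\theta)\mapsto(A,\gamma_{A,B}(\theta))\ \mbox{ is a measure preserving bijection onto }SU(2)\times U(2).
\end{equation}
Second, $\gamma(\theta+\theta')=\gamma(\theta)R_{Ae_2}(\theta')$, where $e_1,e_2$ is the standard basis of $\C^2$. With \eqref{K}, they give for $f,g\geq0$
\begin{equation}\label{dec}
\langle g,Kf\rangle=\int\cb(f\circ\gamma,g\circ\gamma)\,d\gamma,
\end{equation}
where
$$
\cb(\phi,\psi)=\frac1{8\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\phi(\theta')\psi(\theta)\Big|\sin\frac{\theta-\theta'}2\Big|d\theta'd\theta.
$$
We also need the causal form
$$
\cb^+(\phi,\psi)=\frac1{4\pi}\iint_{0<\theta'<\theta<2\pi}\phi(\theta')\psi(\theta)\sin\frac{\theta-\theta'}2\,d\theta'd\theta.
$$
By the substitution $\theta=2\tau$, its norm on $L^{4/3}(\T)\times L^{4/3}(\T)$ is $\sqrt\pi\,c_*$. For $0\leq h\in L^1(\T)$ put
$$
D(h)=\big(\hat h_0^2-|\hat h_1|^2\big)^{1/2}.
$$
This is positive unless $h=0$.

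\begin{lem}\label{L1}
Let $\phi,\psi\in L^{4/3}(\T)$ be nonnegative, and suppose that $h=\frac12(\phi^{4/3}+\psi^{4/3})\neq0$. Then
$$
\cb(\phi,\psi)\leq D(h)^{3/2},\qquad \cb^+(\phi,\psi)\leq\sqrt\pi\,c_*D(h)^{3/2}.
$$
If equality holds in the first inequality, then $\phi=\psi$, and $\phi^{-2/3}$ is a positive trigonometric polynomial of degree at most one.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{circ}
\cb(\phi,\psi)\leq\|\phi\|_{4/3}\|\psi\|_{4/3},
\end{equation}
with equality for nonzero $\phi,\psi$ only if both are constant. We use the sharp Sobolev inequality on the circle (\cite{B}; see also \cite[Theorem 1]{DEKL}),
$$
\|v\|_4^2\leq\|v\|_2^2+2\|v'\|_2^2.
$$
Put $N(\phi)^2=\sum_j|\hat\phi_j|^2/(1+2j^2)$ and $v=(1-2\partial_\theta^2)^{-1}\phi$. Then
$$
N(\phi)^2=\langle\phi,v\rangle\leq\|\phi\|_{4/3}\|v\|_4\leq\|\phi\|_{4/3}N(\phi).
$$
Moreover $|4j^2-1|\geq1+2j^2$, with strict inequality for $|j|\geq2$. Therefore
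$$
\cb(\phi,\psi)=\sum_j\frac{\hat\phi_j\overline{\hat\psi_j}}{1-4j^2}
\leq\Big(\sum_j\frac{|\hat\phi_j|^2}{|4j^2-1|}\Big)^{\frac12}\Big(\sum_j\frac{|\hat\psi_j|^2}{|4j^2-1|}\Big)^{\frac12}\leq N(\phi)N(\psi),
$$
which proves \eqref{circ}. In the case of equality, $\phi$ and $v$ have degree at most one, and $\phi$ is a multiple of $v^3$ by equality in H\"older's inequality. Thus $\phi$ is constant, and so is $\psi$.

Next, identify $\T$ with the unit circle. For $|z|<1$ let $m$ be the orientation preserving M\"obius map of the circle such that $m(1)=1$ and
$$
|(m^{-1})'(\zeta)|=\frac{1-|z|^2}{|\zeta-z|^2}.
$$
Put $\phi_m=|m'|^{3/2}\phi\circ m$, and define $\psi_m$ in the same way. Since
$$
|m(\zeta)-m(\zeta')|=|m'(\zeta)m'(\zeta')|^{1/2}|\zeta-\zeta'|,
$$
and since $m$ preserves the order on $0<\theta<2\pi$, the forms $\cb$ and $\cb^+$ take the same values on $(\phi_m,\psi_m)$ as on $(\phi,\psi)$. Also,
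$$
\frac12\big(\|\phi_m\|_{4/3}^{4/3}+\|\psi_m\|_{4/3}^{4/3}\big)
=\frac{(1+|z|^2)\hat h_0-2\re(z\hat h_1)}{1-|z|^2}.
$$
As $|\hat h_1|<\hat h_0$, the right side attains its minimum over $|z|<1$, and the minimum is $D(h)$. For this $z$ we get $\|\phi_m\|_{4/3}\|\psi_m\|_{4/3}\leq D(h)^{3/2}$, and both inequalities follow.

Equality in the first one forces $\phi_m$ and $\psi_m$ to be the same positive constant. Then $\phi=\psi$, and $\phi^{-2/3}$ is a multiple of $|\zeta-z|^2$.
\end{proof}

It remains to integrate these bounds over all light rays.

\begin{Prop}\label{key}
For every nonnegative $F\in L^1(U(2))$,
$$
\int D(F\circ\gamma)^{3/2}\,d\gamma\leq\Big(\int F\,dU\Big)^{3/2}.
$$
\end{Prop}

We use the following case of Yau's theorem \cite{Y}. Let $\omega_0=i\partial\bar\partial\log|Z|^2$ be the Fubini-Study form on $\CP^3$, so that projective lines have area $2\pi$ and $\int\omega_0^3=(2\pi)^3$. Then every smooth positive volume form of total mass $(2\pi)^3$ equals $\omega^3$ for some K\"ahler form $\omega$ cohomologous to $\omega_0$.

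\begin{proof}[Proof of Proposition \ref{key}]
Put
$$
F_j(\gamma)=\frac1{2\pi}\int_0^{2\pi}e^{ij\theta}F(\gamma(\theta))\,d\theta,\qquad D=(F_0^2-|F_1|^2)^{1/2},\qquad \mathcal I=\int D^{3/2}d\gamma.
$$
By \eqref{mp}, the maps $F\mapsto F_j$ are continuous in $L^1$. By Fatou's lemma we may therefore assume that $F$ is smooth and positive. Then $D$ is smooth and positive.

\emph{Step 1. A coframe on $\CP^3$.} Consider the map
$$
(s,A,B)\mapsto[Z],\qquad Z=(Ae_1,e^sBe_1)\in\C^2\times\C^2,
$$
defined on $\R\times SU(2)^2$. Its image $\mathcal O$ is the complement of two lines in $\CP^3$. Its fibres are the orbits of the simultaneous right multiplication of $A$ and $B$ by a diagonal matrix in $SU(2)$. This action does not change $\gamma_{A,B}$, so $F_0$, $F_1$ and $D$ are functions on $\mathcal O$. Write
$$
A^{-1}dA=\begin{pmatrix}i\alpha_1&-\bar\zeta_1\\ \zeta_1&-i\alpha_1\end{pmatrix},\qquad
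B^{-1}dB=\begin{pmatrix}i\alpha_2&-\bar\zeta_2\\ \zeta_2&-i\alpha_2\end{pmatrix},
$$
and set
$$
\vartheta=\alpha_2-\alpha_1,\qquad\zeta_3=ds+i\vartheta,\qquad\kappa_j=i\zeta_j\wedge\bar\zeta_j.
$$
Then
$$
dZ=i\alpha_1Z+\zeta_1(Ae_2,0)+e^s\zeta_2(0,Be_2)+e^s\zeta_3(0,Be_1).
$$
So each point $(s,A,B)$ determines a basis $\zeta_1,\zeta_2,\zeta_3$ of the $(1,0)$-forms at $[Z]$. Along a fibre, $\zeta_1$ and $\zeta_2$ change by a common phase. The forms $\vartheta$ and $\kappa_j$ are well defined on $\mathcal O$. The Maurer-Cartan equations give $d\alpha_j=\kappa_j$ for $j=1,2$, and hence
\begin{equation}\label{MC}
d\vartheta=\kappa_2-\kappa_1,\qquad\kappa_3=2\,ds\wedge\vartheta.
\end{equation}
The forms $\kappa_1,\kappa_2$ are the area forms, of total area $2\pi$, of the two factors of $\CP^1\times\CP^1\ni([Ae_1],[Be_1])$. Each level set of $s$ is a circle bundle over this product, and $\vartheta$ has integral $2\pi$ on its fibres. Thus the volume form $\kappa=\kappa_1\wedge\kappa_2\wedge\kappa_3$ corresponds to the measure $2(2\pi)^3\,d\gamma\,ds$.

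Let $\omega$ be any K\"ahler form cohomologous to $\omega_0$, and write
$$
\omega=i\sum_{j,k}H_{jk}\,\zeta_j\wedge\bar\zeta_k.
$$
The matrix $H=H(s,A,B)$ is Hermitian and positive definite, and $\omega^3=6\det H\,\kappa$.

\emph{Step 2. The area of the lines.} Fix $s\in\R$ and $U\in U(2)$, and let $e^{i\theta}=\det U$. The projective line $\{[\xi:e^sU\xi]\}$ is parametrized by
$$
A\mapsto(s,A,B),\qquad B=UA\diag(1,e^{-i\theta}).
$$
Note that $\gamma_{A,B}(\theta)=U$. Along this map $\zeta_2=e^{i\theta}\zeta_1$ and $\zeta_3=0$. The $\omega$-area of the line is $2\pi$, so
$$
\int_{SU(2)}\big(H_{11}+H_{22}+2\re(e^{i\theta}H_{21})\big)\,dA=1.
$$
We multiply by $F(U)$, integrate in $U$ and use \eqref{mp}. For every $s$ this gives
\begin{equation}\label{area}
\int\big(F_0(H_{11}+H_{22})+2\re(F_1H_{21})\big)\,d\gamma=\int F\,dU.
\end{equation}

\emph{Step 3. An identity in a thin layer.} On the layer $\{|s|\leq\vr\}$ put
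$$
\sigma=s/\vr,\qquad\beta=\tfrac12(1-\sigma^2)D.
$$
The function $\beta$ vanishes on the boundary of the layer, and $\omega$ is closed. By Stokes' theorem and \eqref{MC},
$$
0=\int\omega\wedge d(\beta\,\vartheta\wedge d\vartheta)
=\int\omega\wedge\big(d\beta\wedge\vartheta\wedge(\kappa_2-\kappa_1)-2\beta\,\kappa_1\wedge\kappa_2\big).
$$
We expand $d\beta$ in the coframe.
\begin{itemize}
\item The $ds$ component contributes $\frac12\partial_s\beta\,(H_{11}-H_{22})\kappa$, where $\partial_s\beta=-\sigma D/\vr$.
\item The $\vartheta$ component contributes nothing.
\item The components along $\zeta_j,\bar\zeta_j$, $j=1,2$, contribute multiples of $H_{3j}\kappa$ and $H_{j3}\kappa$. Their coefficients are $O(1-\sigma^2)$.
\end{itemize}
The last term of the integrand is $-2\beta H_{33}\kappa$. Since $ds=\vr\,d\sigma$, we obtain
\begin{equation}\label{stokes}
\int_{-1}^1\!\int\Big(\sigma D(H_{11}-H_{22})+2\vr(1-\sigma^2)DH_{33}+2\re(c_1H_{31}+c_2H_{32})\Big)d\gamma d\sigma=0.
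\end{equation}
Here $c_1,c_2$ do not depend on $\omega$, and $|c_j|\leq C\vr(1-\sigma^2)$. In this proof $C$ depends only on $F$.

Integrate \eqref{area} over $-1<\sigma<1$ and add \eqref{stokes}. The result is
\begin{equation}\label{trace}
2\int F\,dU=\int_{-1}^1\!\int\operatorname{tr}(TH)\,d\gamma d\sigma,
\end{equation}
where
$$
T=\begin{pmatrix}F_0+\sigma D&F_1&c_1\\ \bar F_1&F_0-\sigma D&c_2\\ \bar c_1&\bar c_2&2\vr(1-\sigma^2)D\end{pmatrix}.
$$
The upper left $2\times2$ block has determinant $(1-\sigma^2)D^2$ and trace $2F_0$. So it is positive definite for $|\sigma|<1$, and its inverse has norm at most $C/(1-\sigma^2)$. Its Schur complement in $T$ is at least
$$
2\vr(1-\sigma^2)D-C\vr^2(1-\sigma^2).
$$
Hence, for small $\vr$ and $|\sigma|<1$, the matrix $T$ is positive definite and
\begin{equation}\label{detT}
\det T\geq(1-C\vr)\,2\vr(1-\sigma^2)^2D^3.
\end{equation}

\emph{Step 4. The choice of $\omega$.} Take $\varrho\in C_0^\infty(-1,1)$ with $0\leq\varrho\leq1$, and let
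$$
\chi=\frac{\varrho(\sigma)(1-\sigma^2)D^{3/2}}{16\,\vr\,\mathcal I}.
$$
This function extends by zero to a smooth function on $\CP^3$, and
$$
\int6\chi\kappa=12(2\pi)^3\iint\chi\,d\gamma ds=\frac34(2\pi)^3\int_{-1}^1\varrho(\sigma)(1-\sigma^2)\,d\sigma<(2\pi)^3.
$$
Choose $c>0$ so that $6\chi\kappa+c\,\omega_0^3$ has total mass $(2\pi)^3$. Yau's theorem provides $\omega$ with this volume form, and then $\det H\geq\chi$. By the arithmetic-geometric mean inequality and \eqref{detT},
$$
\operatorname{tr}(TH)\geq3(\det T\det H)^{1/3}\geq\frac32(1-C\vr)^{1/3}\varrho^{1/3}(1-\sigma^2)D^{3/2}\,\mathcal I^{-1/3}.
$$
We insert this in \eqref{trace}; the resulting inequality no longer involves $\omega$. Letting $\varrho\uparrow1$, we get
$$
2\int F\,dU\geq2(1-C\vr)^{1/3}\,\mathcal I^{2/3}.
$$
The proposition follows as $\vr\to0$.
\end{proof}

\section{\large Proof of the Main Results}

We begin with the sharp inequality on $\cm$.

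\begin{lem}\label{LM}
If $\|f\|_{4/3}=\|g\|_{4/3}=1$, then $|\langle g,Kf\rangle|\leq1$. If equality holds, there is a bubble $u$ such that $f=\pm u^3$ and $g=\pm u^3$.
\end{lem}
\begin{proof}
Let $F=\frac12(|f|^{4/3}+|g|^{4/3})$. By \eqref{dec}, Lemma \ref{L1} and Proposition \ref{key},
$$
|\langle g,Kf\rangle|\leq\langle|g|,K|f|\rangle\leq\int D(F\circ\gamma)^{3/2}d\gamma\leq1.
$$
In particular $\|Kf\|_4\leq\|f\|_{4/3}$ for all $f$.

Suppose that equality holds. Then, on almost every ray, either $F$ vanishes or the equality case of Lemma \ref{L1} occurs. So $|f|=|g|$ almost everywhere. Put $u=|f|^{1/3}$. We have $\langle u^3,Ku^3\rangle=1$ and $\|Ku^3\|_4\leq1$, so equality in H\"older's inequality gives
\begin{equation}\label{EL}
Ku^3=u.
\end{equation}

\emph{Positivity.} Jensen's inequality and \eqref{EL} give $u\geq(Ku)^3$. Applying $K^n$ and using Jensen's inequality again, we find $K^nu\geq(K^{n+1}u)^3$. Hence $u\geq(K^nu)^{3^n}$ for all $n$. By \eqref{gap}, $K^3$ maps $L^2$ into $H^3(\cm)\subset C(\cm)$, and $K^nu\to\int u\,dU>0$ uniformly. Thus $u$ is bounded below by a positive constant.

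The equality $|\langle g,Kf\rangle|=\langle|g|,K|f|\rangle$ now implies $|\langle\operatorname{sgn}g,K\operatorname{sgn}f\rangle|=1$. By \eqref{gap}, both signs are constant.

\emph{The function $w=u^{-2}$ is a quadratic form.} It is bounded, and it is a trigonometric polynomial of degree at most one on almost every ray. By \eqref{mp}, for almost every $(U,\xi)$,
\begin{equation}\label{van}
\int_0^{2\pi}w(UR_\xi(\theta))e^{ij\theta}\,d\theta=0\qquad(|j|\geq2).
\end{equation}
Let $\pi_{k,l}$ be the irreducible representation of $U(2)$ whose matrix coefficients are the functions $e^{ik\tau}\mathcal Y_l$. The weights of the circle $R_\xi(\cdot)$ in it are $\frac{k-l}2,\frac{k-l}2+1,\dots,\frac{k+l}2$.

By \eqref{van}, the operator $\int w(U)\pi_{k,l}(U)\,dU$ annihilates every weight space of $R_\xi(\cdot)$ whose weight has modulus at least $2$. This holds for almost every $\xi$, and so for every $\xi$ by continuity. The span of these spaces over all $\xi$ is an invariant subspace, and it is nonzero if $|k|+l>2$. For such $(k,l)$ the operator therefore vanishes.

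So $w$ is a combination of the functions $e^{ik\tau}\mathcal Y_l$ with $|k|+l\leq2$ and $k\equiv l\pmod2$. That is, $w$ is the restriction of a real quadratic form on $\R^6$. It has no zero on $\cm$. Indeed, near a zero we would have $w\leq C\operatorname{dist}^2$, and $u^4=w^{-2}$ would not be integrable in dimension four.

\emph{Identification of $w$.} The form $w$ is positive on $\cn$. By Finsler's lemma \cite{Fi}, it becomes positive definite after adding a suitable multiple of $[X,X]$, and this does not change it on $\cn$. Simultaneous diagonalization gives orthonormal coordinates in which
$$
w=\sum_js_jY_j^2,\qquad s_j>0.
$$
Let $\epsilon_1=\epsilon_2=1$ and $\epsilon_3=\dots=\epsilon_6=-1$. By \eqref{EL} and \eqref{amb}, on $\cn$ we have
$$
w^{-3/2}=\Box_{2,4}w^{-1/2}=-\Big(\sum_j\epsilon_js_j\Big)w^{-3/2}+3\Big(\sum_j\epsilon_js_j^2Y_j^2\Big)w^{-5/2}.
$$
So $\sum_j\epsilon_js_j^2Y_j^2=c\sum_js_jY_j^2$ on $\cn$ for some constant $c$. For $j\leq2<k$, evaluate this at the null vector with $Y_j=Y_k=1$ and all other coordinates zero. We get $s_j-s_k=c$. Hence $s_1=s_2$ and $s_3=\dots=s_6$, and
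$$
w=(s_1+s_3)(Y_1^2+Y_2^2)\quad\mbox{on }\cn.
$$
The equation $Lu=u^3$ forces $s_1+s_3=1$. Thus $u$ is a bubble.
\end{proof}

We turn to \eqref{CW}, and assume $(V_1)$--$(V_3)$. The operator $K$ is bounded on $L^1$ and compact on $L^2$. By Krasnosel'skii's interpolation theorem \cite{Kr}, it is compact on $L^{4/3}$. It is also bounded from $L^{4/3}$ to $L^4$, so H\"older's inequality shows that it is compact from $L^{4/3}$ to $L^2$. By duality it is bounded from $L^2$ to $L^4$.

The operator $G=(L+V)^{-1}$ is compact on $L^2$ and satisfies
\begin{equation}\label{res}
G=K-KVK+KVGVK.
\end{equation}
Consequently $G$ extends to a bounded symmetric operator from $L^{4/3}$ to $L^4$. Both $G-K:L^{4/3}\to L^4$ and $G:L^{4/3}\to L^2$ are compact. By $(V_2)$, a function $u\in L^4$ solves \eqref{CW} if and only if $u=Gu^3$. Set
$$
\Lambda=\sup\{\langle f,Gf\rangle:\ \|f\|_{4/3}=1\}.
$$

\begin{lem}\label{LE}
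$\Lambda>1$.
\end{lem}
\begin{proof}
The maps $U\mapsto BUA^{-1}$ commute with $L$. So we may assume that the ray in $(V_3)$ is
$$
\gamma_0=\gamma_{I,I}=\{U:U_{11}=1\}.
$$
For $0<r<1$ put
$$
u_r(U)=\frac{\sqrt{1-r^2}}{|1-rU_{11}|}.
$$
This is the bubble with $Y_1=(X_1-rX_3)/\sqrt{1-r^2}$ and $Y_2=(X_2+rX_4)/\sqrt{1-r^2}$. Hence $Ku_r^3=u_r$. The powers of $U_{11}$ are orthogonal and $\int|U_{11}|^{2n}dU=1/(n+1)$. Therefore
$$
\|u_r\|_4^4=(1-r^2)^2\sum_{n\geq0}(n+1)r^{2n}=1,\qquad
\|u_r\|_2^2=(1-r^2)\sum_{n\geq0}\frac{r^{2n}}{n+1}.
$$
The last sum tends to infinity as $r\to1$. So $v_r=u_r/\|u_r\|_2$ tends to zero uniformly outside every neighbourhood of $\gamma_0$, and $v_r\rightharpoonup0$ in $L^2$.

The probability measures $v_r^2dU$ are invariant under right multiplication by $\diag(1,e^{i\theta})$. They must therefore converge weakly to the uniform measure on $\gamma_0$. By \eqref{res} and the compactness of $G$ on $L^2$,
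$$
\aligned
\langle u_r^3,Gu_r^3\rangle&=1+\|u_r\|_2^2\big(-\langle Vv_r,v_r\rangle+\langle Vv_r,GVv_r\rangle\big)\\
&=1+\|u_r\|_2^2\Big(-\frac1\pi\int_{\gamma_0}V\,d\tau+o(1)\Big).
\endaligned
$$
By $(V_3)$, this exceeds $1$ for $r$ close to $1$.
\end{proof}

\begin{lem}\label{LA}
The supremum $\Lambda$ is attained.
\end{lem}
\begin{proof}
Ekeland's variational principle gives a maximizing sequence with $\|f_n\|_{4/3}=1$ and
$$
Gf_n-\Lambda f_n^{1/3}\to0\quad\mbox{in }L^4.
$$
We may assume that $f_n\rightharpoonup f$ in $L^{4/3}$. Then $Gf_n\to Gf$ in $L^2$, so $f_n^{1/3}$ converges in $L^2$. Along a subsequence, $f_n\to f$ almost everywhere.

Let $m=\|f\|_{4/3}^{4/3}\in[0,1]$. The Brezis-Lieb lemma \cite{BL} gives $\|f_n-f\|_{4/3}^{4/3}\to1-m$. Since $G-K$ is compact,
$$
\langle f_n,Gf_n\rangle=\langle f,Gf\rangle+\langle f_n-f,K(f_n-f)\rangle+o(1).
$$
By Lemma \ref{LM},
$$
\Lambda\leq\Lambda m^{3/2}+(1-m)^{3/2}\leq\Lambda m+1-m.
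$$
As $\Lambda>1$, this forces $m=1$. Hence $f_n\to f$ strongly, and $f$ is a maximizer.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
Lemmas \ref{LK} and \ref{LM} give \eqref{main} with the constant
$$
8\pi^4(2\pi^3)^{-3/2}=\sqrt{8/\pi}.
$$
By Lemmas \ref{LM} and \ref{LB}, every extremal pair has the stated form. Conversely, $K1=1$, so equality holds for $f=g=\Omega^3=8|Q(x+ie_0)|^{-3}$. Up to a constant factor, every function \eqref{ext} is obtained from this one by a translation, a dilation and a Lorentz transformation. These maps preserve the ratio of the two sides of \eqref{main}. The last assertion follows by duality. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
The strip is a fundamental domain for $\cm$. By Duhamel's formula, $u=K^+f$, where
$$
K^+f(\tau,\cdot)=\int_0^\tau M_{\tau-\tau'}f(\tau',\cdot)\sin(\tau-\tau')\,d\tau'.
$$
Comparing with \eqref{K2}, we see that the kernel of $K^+$ is twice the restriction of the kernel of $K$ to $\tau'<\tau$. On a ray, $\tau=\theta/2$. So \eqref{dec} holds with $K^+$ and $\cb^+$ in place of $K$ and $\cb$.

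Let $\|f\|_{4/3}=\|g\|_{4/3}=1$ and $F=\frac12(|f|^{4/3}+|g|^{4/3})$. By Lemma \ref{L1} and Proposition \ref{key},
$$
|\langle g,K^+f\rangle|\leq\sqrt\pi\,c_*\int D(F\circ\gamma)^{3/2}d\gamma\leq\sqrt\pi\,c_*.
$$
Returning to the measure $d\tau d\eta$ multiplies this constant by $(2\pi^3)^{-1/2}$, which gives the estimate.

For $f=f(\tau)$ the equation is $u''+u=f$, and the estimate reduces to the definition of $c_*$. The solution operator of this ordinary differential equation is compact from $L^{4/3}(0,\pi)$ to $L^4(0,\pi)$. Hence its norm $c_*$ is attained. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{T3}.}
The action of a solution is $\frac{\pi^3}2\|u\|_4^4$.

(i) A nontrivial solution satisfies $u=Ku^3$. By Lemma \ref{LM},
$$
\|u\|_4^4=\langle u^3,Ku^3\rangle\leq\|u\|_4^6,
$$
so $\|u\|_4\geq1$. If equality holds, then $u$ or $-u$ is a bubble. Conversely, a bubble is a solution, and its cube is extremal by Lemma \ref{LB} and Theorem \ref{T1}. Hence $\|u\|_4=1$ for every bubble.

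(ii) The maximizer $f$ of Lemma \ref{LA} satisfies $Gf=\Lambda f^{1/3}$. So $u=\Lambda^{-1/2}f^{1/3}$ satisfies $Gu^3=u$, and it is a nontrivial solution of \eqref{CW}. By Lemma \ref{LE}, $\|u\|_4^4=\Lambda^{-2}<1$. Any nontrivial solution $v$ satisfies
$$
\|v\|_4^4=\langle v^3,Gv^3\rangle\leq\Lambda\|v\|_4^6,
$$
and therefore $\|v\|_4^4\geq\Lambda^{-2}$. Thus $u$ has least action. \hfill$\Box$

\end{document}
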